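# Character sums and trace functions over arbitrary subspaces of finite fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $\delta>0$ and a prime power $q\ge q_0(\delta)$. We prove power-saving bounds, uniform in $n$, for multiplicative character sums over every affine $\mathbb F_q$-subspace of $\mathbb F_{q^n}$ of dimension at least $\delta n$, apart from the unavoidable contribution of subfields. This solves a problem of Chang for large fixed $q$. We prove similar bounds for incomplete Kloosterman sums and for a general class of trace functions. In large fixed characteristic we deduce the Paley graph conjecture for sets of small doubling, and its analogue with a bounded number of summands for arbitrary sets.

## 1. Introduction

Let $k=\mathbb F_q$ have characteristic $p$, let $E=\mathbb F_{q^n}$, and put $N=q^n$. All subfields of $E$ are understood to contain $k$. Let $V\subset E$ be an affine $k$-subspace of dimension $d$, and let $\chi$ be a nontrivial multiplicative character of $E$, with $\chi(0)=0$.

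Completion gives $|\sum_{x\in V}\chi(x)|\le N^{1/2}$, which is trivial for $d\le n/2$. Chang [C2, Problem 2] asked for nontrivial bounds for general subspaces; see also the account in [Re, §1].

### 1.1. Earlier results

*General subspaces.* For $q=p$, and $V$ of dimension at least $\delta n$ satisfying a genericity condition, Chang [C2] saved a power of $\log p$ when $n\ll p(\log p)^{-4}$. Reis [Re] proved the bound $nq^{d-1/2}$ in the absence of a subfield obstruction. Both results need $q$ to grow with $n$, and neither saves a fixed power of $N$ as $n\to\infty$.

*Intervals.* Much more is known for the span of $1,\theta,\dots,\theta^{d-1}$, where $E=k(\theta)$. Burgess [Bu] obtained a power saving for $d>(1/4+\varepsilon)n$. For large fixed $q$, Sawin and Shusterman obtained almost square-root cancellation on these spaces and their translates. They treat characters in [SS1], and trace functions with slopes at most $1$ at infinity and no Artin–Schreier factor in [SS2].

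*Sumsets.* The Paley graph conjecture predicts a power saving in $\sum_{a\in A,b\in B}\chi(a+b)$ for $|A|,|B|\ge N^\delta$, when subfields do not interfere. Karatsuba's method [Kar] needs one set of size $N^{1/2+\delta}$. In prime fields, Hanson [Ha] treats three summands of size comparable to $p^{1/2}$. Under small doubling hypotheses in prime fields, the exponent $1/2$ has been lowered to $4/9$ [C1] and then to $1/3$; see [ScS].

### 1.2. New results

For $0<\delta\le1$ put
$$\eta(\delta)=\lceil 2/\delta\rceil^{-2}\,4^{-\lceil 2/\delta\rceil}.$$

**Theorem A.** *For every $0<\delta\le1$ there are $\varepsilon>0$ and $q_0$ with the following property. If $q\ge q_0$, $n\ge1$, $\chi$ is nontrivial, and $V\subset E$ is any affine $k$-subspace with $|V|\ge N^\delta$, then*
$$\Big|\sum_{x\in V}\chi(x)\Big|\le |V|N^{-\varepsilon}+\frac2\delta\max_{F,c}|V\cap cF| .$$
*Here $c\in E^\times$, and $F$ runs over the subfields such that $\chi$ is trivial on $F^\times$. An empty maximum is $0$.*

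For prime $n$ the last term is at most $2q/\delta$. In general some such term is needed, because $\chi$ is constant on $cF^\times$.

Write $V=v+V_0$ with $V_0$ linear. Call $V$ **$\delta$-spread** if $d\ge\delta n$ and
$$\dim(V_0\cap cF)\le d-\delta n\quad\text{for all proper subfields }F\text{ and all }c\in E^\times .$$
If $n$ is prime, every affine subspace of dimension at least $\delta n+1$ is $\delta$-spread.

Admissible trace functions and their complexity are defined in §2. With $\psi$ a nontrivial additive character, examples are $\chi(x)$, $\psi(a/x+bx)$ for $a\neq0$, $\chi(x)\psi(g(x))$ for any polynomial $g$, and the normalized hyper-Kloosterman sums $\mathrm{Kl}_r(x)$.

**Theorem B.** *Let $t:E\to\mathbb C$ be admissible of complexity at most $C$, and let $V$ be $\delta$-spread. Then*
$$\Big|\sum_{x\in V}t(x)\Big|\le \big(Cq^{-\eta(\delta)}\big)^n|V| .$$
*In particular, the sum is at most $|V|N^{-\eta(\delta)/2}$ in absolute value if $q\ge C^{2/\eta(\delta)}$.*

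This gives new cases even for intervals, since there is no condition on the slopes at infinity. An interval is $\delta$-spread once $d\ge2\delta n+1$. Indeed, $W=V_0\cap cF$ satisfies $W\cap\theta W=0$, so $2\dim W\le d+1$.

The usual character expansion of the indicator function of primitive elements has $N^{o(1)}$ total weight. So for $q\ge4^{2/\eta(\delta)}$, every $\delta$-spread $V$ contains
$$\frac{\varphi(N-1)}{N-1}\,|V|\,\big(1+O_\delta(N^{-\eta(\delta)/4})\big)$$
primitive elements. For large prime $n$ one may therefore prescribe any $\lfloor(1-\delta)n\rfloor-1$ coordinates of a primitive element, in any basis. Earlier results for arbitrary bases allow about half of the coordinates [Sw], or need $q$ large in terms of $n$ [Re].

**Theorem C.** *Let $0<\delta\le 1$ and let $p\ge p_0(\delta)$ be prime. There are $r\ge2$ and $\varepsilon>0$, depending only on $\delta$ and $p$, with the following property. Let $E=\mathbb F_{p^n}$ and $N=p^n$, and suppose that $\chi$ is nontrivial on every subfield with at least $N^{\delta/4}$ elements.*

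*(a) For all $A_1,\dots,A_r\subset E$ with $|A_i|\ge N^\delta$,*
$$\sum_{a_1\in A_1,\dots,a_r\in A_r}\chi(a_1+\dots+a_r)\ll_{\delta,p}N^{-\varepsilon}|A_1|\cdots|A_r| .$$

*(b) For all $A,B\subset E$ with $|A|,|B|\ge N^\delta$ and $|A+A|\le N^\varepsilon|A|$,*
$$\sum_{a\in A,\,b\in B}\chi(a+b)\ll_{\delta,p}N^{-\varepsilon}|A||B| .$$

The hypothesis on $\chi$ holds for every nontrivial character if $n>4/\delta$ is prime, and for the quadratic character if $n$ is odd.

Our thresholds $q_0$ and $p_0$ are doubly exponential in $1/\delta$. We prove nothing for small fields such as $\mathbb F_2$, and we do not prove the Paley graph conjecture for two arbitrary sets.

### 1.3. Method

We start from the idea used by Guo, Lin and Tang [GLT] for Kloosterman sums over the line $k\subset E$; see also [FW]. Tensor induction turns a trace function over $E$ into one over $k$, whose sheaf is geometrically a tensor product of $n$ Frobenius conjugates. On a line it suffices to kill $H^2_c$. On $V$ we must kill a positive proportion of the top cohomology groups, and bound the remaining Betti numbers by $C^n$.

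Over $\bar k$, the $n$ conjugate linear forms on $V$ admit the iterated Cauchy–Schwarz argument of Gowers, in the form used by Green and Tao [GT]. The number of steps is bounded in terms of $\delta$ (§6). The argument ends with Gowers norms of trace functions, as studied in [FKM].

The subspaces needed for this argument are not defined over $k$. Applying it to sums over extensions of $E$ is not enough, because Frobenius eigenvalues can cancel there without cancelling over $k$. We therefore prove a Cauchy–Schwarz inequality for cohomological degree (§§4–5). Its precursor is the cohomological Weyl differencing of Browning and Sawin [BS] for Artin–Schreier sheaves.

## 2. Conventions and admissible functions

A variety is a separated scheme of finite type over a field. Sheaves and complexes are constructible, with $\overline{\mathbb Q}_\ell$-coefficients, where $\ell\ne p$. Cohomology is taken over $\bar k$, and $D$ denotes Verdier duality. The *constituents* of a complex are the simple subquotients of its perverse cohomology sheaves. We put
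$$h(K)=\sum_i\dim H^i_c(X,K).$$

An element $\tau\in\mathrm{Gal}(\overline{\mathbb Q}_\ell/\mathbb Q_\ell)$ acts on coefficients. The resulting equivalence $K\mapsto K^\tau$ commutes with the six operations, preserves perversity, and applies $\tau$ to Frobenius traces.

Duality gives $R\Gamma_c(K\otimes K')^\vee=R\mathrm{Hom}(K,DK')$. Hence, for $K,K'\in{}^pD^{\le0}$,
$$H_c^i(K\otimes K')=0\ \ (i>0),\qquad H^0_c(K\otimes K')^\vee=\mathrm{Hom}({}^p\mathcal H^0K,\,D\,{}^p\mathcal H^0K').\tag{1}$$

Let $S\subset\mathbb A^1(\bar k)$ be finite and let $\mathcal F$ be lisse on $\mathbb A^1\setminus S$. We always extend such a sheaf by zero to $\mathbb A^1$, and we put
$$\mathrm{Sw}(\mathcal F)=\sum_{x\in S\cup\{\infty\}}\mathrm{Swan}_x\mathcal F,\qquad c(\mathcal F)=(3+|S|)\operatorname{rank}\mathcal F+\mathrm{Sw}(\mathcal F).$$

**Definition.** A function $t:E\to\mathbb C$ is *admissible of complexity at most $C$* if there are a dense open $U\subset\mathbb A^1_E$, with geometric complement $S$, and a morphism of varieties $f:X\to U_{\bar k}$ with the following property. For every $\ell\neq p$ there are an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$ and a lisse sheaf $\mathcal F$ on $U$ with $c(\mathcal F)\le C$ such that:

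- **(A1)** $\mathcal F$ is mixed of weights $\le0$, and $t$ is its trace function, extended by zero.
- **(A2)** A shift of $\mathcal F_{\bar k}$ is a direct summand of $Rf_!\overline{\mathbb Q}_\ell$.
- **(A3)** Every irreducible subquotient of the lisse sheaf $\mathcal F_{\bar k}$ is ramified at some point of $S$.

Condition (A3) excludes functions such as $\psi(x)$ and $\psi(x^2)$, which are constant on large subspaces.

**Examples.** Let $g_1\ne0$ and $g_2$ be rational functions of degree at most $\Delta$. Suppose that at some finite point either $g_2$ has a pole of order prime to $p$, or $g_2$ is regular and $\chi^{\operatorname{ord}g_1}\neq1$. Then $\chi(g_1(x))\psi(g_2(x))$ is admissible of complexity at most $3+4\Delta$. For $X$ take the Kummer–Artin–Schreier cover. In particular $\chi(x)$ is admissible, and its complexity is at most $4$.

For $r\ge2$, the Kloosterman sheaf has rank $r$ and is geometrically irreducible. It has nontrivial unipotent monodromy at $0$ and Swan conductor $1$ at $\infty$ [K1, Chapters 4 and 7]. Up to shift and twist it is the direct image with compact supports of $\mathcal L_\psi(x_1+\dots+x_r)$ under the product map. So the normalized $\mathrm{Kl}_r$ is admissible of complexity at most $4r+1$.

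## 3. An exponential bound for Betti numbers

In this section we work over $\bar k$.

**Proposition 1.** *Let $\mathcal F_1,\dots,\mathcal F_n$ be lisse on dense open subsets of $\mathbb A^1$, and let $\lambda_i:\mathbb A^d\to\mathbb A^1$ be any affine-linear maps. Then*
$$h\Big(\bigotimes_{i}\lambda_i^*\mathcal F_i\Big)\le\prod_i c(\mathcal F_i).$$

*Proof.* For a complex $G$ on $\mathbb A^1$, let $r(G)$ be the total dimension of its generic stalk. Let $\mathcal F$ be lisse of rank $\rho$ on $\mathbb A^1\setminus S$. We first prove
$$h(\mathcal F\otimes G)\le\rho\,h(G)+(c(\mathcal F)-\rho)\,r(G).\tag{2}$$

A perverse sheaf on $\mathbb A^1$ has compactly supported cohomology only in degrees $0$ and $1$. The perverse spectral sequence therefore degenerates, and $h(G)=\sum_jh({}^p\mathcal H^jG)$. The same additivity holds for $r$, and $\mathcal F\otimes-$ is exact for the perverse $t$-structure. So we may assume that $G$ is perverse.

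Write $e(\cdot)$ for the compactly supported Euler characteristic. We claim that
$$e(\mathcal F\otimes G)\le\rho\,e(G)+\big(\rho|S|+\mathrm{Sw}(\mathcal F)\big)r(G).\tag{3}$$
Both sides are additive, so we may take $G$ simple. For a skyscraper, (3) is clear. Otherwise $G=\mathcal G[1]$ for a middle extension sheaf $\mathcal G$ of rank $r$. The Grothendieck–Ogg–Shafarevich formula reads
$$e(G)=\sum_{x\in\mathbb A^1}\big(r-\dim\mathcal G_x+\mathrm{Swan}_x\mathcal G\big)+\mathrm{Swan}_\infty\mathcal G-r .$$
Apply it also to $\mathcal F\otimes\mathcal G$. A local term at a finite point outside $S$ is multiplied by $\rho$. At a point of $S$ the drop in rank is $\rho r$. At every point,
$$\mathrm{Swan}_x(\mathcal F\otimes\mathcal G)\le\rho\,\mathrm{Swan}_x\mathcal G+r\,\mathrm{Swan}_x\mathcal F .$$
These facts give (3).

The group $H^1_c(\mathcal F\otimes G)$ is a quotient of $H^2_c(\mathcal F\otimes\mathcal H^{-1}G)$, so its dimension is at most $\rho\,r(G)$. For perverse sheaves $h=e+2\dim H^1_c$. Since $e(G)\le h(G)$, (3) implies (2).

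Now induct on $n$, for all $d$ at once. For $n=0$ both sides equal $1$. For the inductive step, take $G=R\lambda_{n!}\bigotimes_{i<n}\lambda_i^*\mathcal F_i$. The induction hypothesis on $\mathbb A^d$ gives $h(G)\le\prod_{i<n}c(\mathcal F_i)$. On a general fibre of $\lambda_n$, which is an affine space or empty, it gives the same bound for $r(G)$. The projection formula and (2) finish the proof. ∎

## 4. A substitute for complex conjugation

**Lemma 2.** *Let $g:X\to Y$ be a morphism of varieties over a perfect field of characteristic $p$. There is a proper morphism $g':X'\to Y$, with $X'$ smooth, such that for every $\ell\ne p$ the complex $Rg_!\overline{\mathbb Q}_\ell$ is obtained from $Rg'_*\overline{\mathbb Q}_\ell$ by taking shifts, cones and direct summands. The number of operations is bounded independently of $\ell$.*

*Proof.* We induct on $\dim X$ and allow $X'$ to be disconnected. By excision and induction, we may add or remove closed subsets of smaller dimension. So we may assume that $X$ is integral.

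By Nagata's theorem, $X$ is dense open in an integral variety $\bar X$ proper over $Y$. By de Jong [dJ, Theorem 4.1] there is a proper, surjective, generically étale map $a:X_1\to\bar X$ with $X_1$ smooth and integral. Shrink $X$ so that $a$ is finite étale over it. Then $Rg_!\overline{\mathbb Q}_\ell$ is a direct summand of the corresponding complex for $a^{-1}(X)\to Y$. Finally, $X_1\setminus a^{-1}(X)$ has smaller dimension. ∎

For a smooth proper variety over a finite field, the characteristic polynomial of Frobenius on each $H^i$ lies in $\mathbb Z[T]$ and is independent of $\ell$ [De, 3.3.9]. Taking $Y$ to be a point in Lemma 2 gives the following.

$(\ast)$ *For a variety $Z$ over a finite field, $\dim H^*_c(Z,\overline{\mathbb Q}_\ell)$ is bounded independently of $\ell$. The Frobenius eigenvalues on it are roots of a nonzero integer polynomial independent of $\ell$.*

**Proposition 3.** *Let $g_a:X_a\to Y_a$ be finitely many morphisms of varieties over $\bar k$. There are a prime $\ell\ne p$ and $\tau\in\mathrm{Gal}(\overline{\mathbb Q}_\ell/\mathbb Q_\ell)$ such that $A^\tau\cong DA$ for every constituent $A$ of every $Rg_{a!}\overline{\mathbb Q}_\ell$.*

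The proof uses the orthogonality of trace functions of perverse sheaves, as in [K2, Chapter 1]. The point is to test it over a single finite field, chosen before $\ell$.

*Proof.* By taking disjoint unions and applying Lemma 2, we reduce to one proper morphism $g:X\to Y$ with $X$ smooth. It is defined over some $\mathbb F_{Q_0}$. We take $Q_0$ to be a square, so that half Tate twists are defined over $\mathbb Q_\ell$.

*Step 1: bounds valid for all $\ell$.* Let $g_j$ be the restriction of $g$ to the union of the components of dimension $j$. Put
$$P=\bigoplus_jRg_{j*}\overline{\mathbb Q}_\ell[j]\,(j/2),\qquad\mathcal P=\bigoplus_i{}^p\mathcal H^i(P)(i/2).$$
The perverse sheaf $\mathcal P$ is pure of weight $0$. It satisfies $D\mathcal P\cong\mathcal P$, and $\mathcal P^\tau\cong\mathcal P$ for every $\tau$. Geometrically, $\mathcal P$ is semisimple and $P\cong\bigoplus_i{}^p\mathcal H^i(P)[-i]$ [BBD, 5.3.8, 5.4.1, 5.4.5].

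By $(\ast)$ choose an integer $\beta\ge1$, independent of $\ell$, with
$$h(\mathcal P\otimes\mathcal P)=\dim H_c^*(X\times_YX,\overline{\mathbb Q}_\ell)\le\beta .$$
Then $h(A\otimes A')\le\beta$ for any two geometric constituents $A,A'$ of $\mathcal P$. By (1), the geometric endomorphism algebra of $\mathcal P$ has dimension at most $\beta$. So there are at most $\beta$ geometric constituents.

Fix $Q=Q_0^m$ with $\beta!\mid m$ and $Q^{1/2}>4\beta^2$. The Frobenius of $\mathbb F_Q$ fixes the isomorphism class of every geometric constituent. By [BBD, 5.3.9], the simple subquotients of $\mathcal P$ over $\mathbb F_Q$ are therefore geometrically simple. Every geometric constituent comes from one of them.

*Step 2: the choice of $\ell$.* Let $A_0$ be such a subquotient and let $y\in Y(\mathbb F_Q)$. The truncation triangles and exact sequences that exhibit $A_0$ split geometrically. So each stalk cohomology group of $A_0$ at $y$ is, up to a half Tate twist, a Frobenius-equivariant subquotient of $H^*(X_y,\overline{\mathbb Q}_\ell)$.

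Apply $(\ast)$ to the finitely many fibres $X_y$. We obtain a finite Galois extension $\Lambda\subset\mathbb C$ of $\mathbb Q$, independent of $\ell$, whose copy in $\overline{\mathbb Q}_\ell$ contains the values on $Y(\mathbb F_Q)$ of the trace functions of all the $A_0$.

By Chebotarev's theorem there is an unramified prime of $\Lambda$, above some $\ell\neq p$, whose Frobenius element is complex conjugation. Use it to embed $\Lambda$ in $\overline{\mathbb Q}_\ell$. Complex conjugation on $\Lambda$ then extends to an element $\tau\in\mathrm{Gal}(\overline{\mathbb Q}_\ell/\mathbb Q_\ell)$.

*Step 3: orthogonality.* Let $A$ be a geometric constituent, with model $A_0$. Let $u,u':Y(\mathbb F_Q)\to\Lambda$ be the trace functions of $A_0$ and $DA_0$. The trace functions of $A_0^\tau$ and $(DA_0)^\tau$ are $\bar u$ and $\bar u'$. All four objects are simple subquotients of $\mathcal P$.

Apply the trace formula to the tensor product of two of them. By (1) only degrees $i\le0$ occur, and $H^i_c$ has weights $\le i$. The negative degrees therefore contribute at most $\beta Q^{-1/2}$.

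For $A_0\otimes DA_0$, the group $H^0_c$ is dual to $\mathrm{End}(A)$, a line with trivial Frobenius action. Thus
$$\Big|\sum uu'\Big|\ge1-\beta Q^{-1/2}>\tfrac34 .$$
Also $\sum|u'|^2\le\beta$. If $A^\tau\not\cong DA$, then $H^0_c(A\otimes A^\tau)=0$ by (1), so $\sum|u|^2\le\beta Q^{-1/2}$. The Cauchy–Schwarz inequality would then give $9/16<\beta^2Q^{-1/2}<1/4$, a contradiction. ∎

## 5. Cauchy–Schwarz for cohomological degree

We continue to work over $\bar k$. For a sheaf $\mathcal G$ on an affine space $X$, define
$$s(\mathcal G)=2\dim X-\max\{i:H^i_c(X,\mathcal G)\neq0\}\in[0,\infty].$$
By the Künneth formula, $s$ is additive under external tensor products. It is unchanged by pullback along a surjective affine-linear map.

**Lemma 4.** *Let $W,Y$ be affine spaces and let $\pi:W\times Y\to Y$ be the projection. Let $\mathcal K$ be a sheaf on $W\times Y$ and $\mathcal G$ a sheaf on $Y$. Suppose that $A^\tau\cong DA$ for every constituent $A$ of $P=R\pi_!\mathcal K$. Then*
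$$s(\mathcal K\otimes\pi^*\mathcal G)\ge\tfrac12\,s(\mathrm{pr}_0^*\mathcal K\otimes\mathrm{pr}_1^*\mathcal K^\tau),$$
*where $\mathrm{pr}_0,\mathrm{pr}_1:W\times W\times Y\to W\times Y$ are the two projections.*

*Proof.* If $P=0$, the left side is infinite. Otherwise let $a$ be maximal with ${}^p\mathcal H^aP\ne0$. Put $w=\dim W$ and $b=\dim Y$.

The support of $\mathcal H^jP$ has dimension at most $\min(a-j,b)$. Hence $H^i_c(Y,\mathcal G\otimes\mathcal H^jP)=0$ for $i>a-j+b$. It follows that $\mathcal G\otimes P$ has no compactly supported cohomology above degree $a+b$. So the left side is at least $2w+b-a$.

Let $A$ be a simple quotient of ${}^p\mathcal H^aP$. Then $A^\tau$ is a quotient of ${}^p\mathcal H^aP^\tau$, so $A\cong D(A^\tau)$ embeds in $D\,{}^p\mathcal H^aP^\tau$. Applying (1) to $P[a]$ and $P^\tau[a]$ gives $H^{2a}_c(Y,P\otimes P^\tau)\neq0$. By the Künneth formula,
$$s(\mathrm{pr}_0^*\mathcal K\otimes\mathrm{pr}_1^*\mathcal K^\tau)\le2(2w+b)-2a.\qquad∎$$

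For $\omega\in\{0,1\}^m$ write $|\omega|=\sum_a\omega_a$. On $\mathbb A^{2m}$, with coordinates $x_a^0,x_a^1$, put $z_\omega=\sum_ax_a^{\omega_a}$.

**Lemma 5.** *Let $\mathcal F$ be lisse on $\mathbb A^1\setminus S$ and satisfy (A3). For every $m\ge1$ and every $\tau$, the sheaf*
$$\mathcal U_m(\mathcal F)=\bigotimes_{\omega\in\{0,1\}^m}z_\omega^*\mathcal F^{\tau^{|\omega|}}$$
*satisfies $s(\mathcal U_m(\mathcal F))\ge1$.*

*Proof.* Let $\Omega$ be the open set on which no $z_\omega$ lies in $S$. Let $\mathcal R$ be the tensor product of the factors with $\omega\ne0$. By Poincaré duality, the group $H_c^{4m}$ is dual to $\mathrm{Hom}_\Omega(z_0^*\mathcal F,\mathcal R^\vee)$.

In suitable coordinates $z_0$ is a coordinate projection. So $\pi_1(\Omega)\to\pi_1(\mathbb A^1\setminus S)$ is surjective. If the Hom group were nonzero, $\mathcal R^\vee$ would therefore have a subquotient $z_0^*\mathcal A$, with $\mathcal A$ an irreducible subquotient of $\mathcal F$.

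By (A3), $z_0^*\mathcal A$ is ramified along a hyperplane $z_0=x$ with $x\in S$. But $\mathcal R$ is lisse at the generic point of that hyperplane, because no other $z_\omega$ is proportional to $z_0$. This is a contradiction. ∎

Let $(l_i)_{i\in I}$ be linear forms, and let $B,J\subset I$ be disjoint. Say that $B$ is *independent modulo $J$* if the $l_i$ with $i\in B$ are linearly independent modulo the span of the $l_j$ with $j\in J$.

**Proposition 6.** *Let $(\lambda_i)_{i\in I}$ be finitely many affine-linear functions on $\mathbb A^d$, with linear parts $l_i$. Suppose that $I=B\sqcup J_1\sqcup\dots\sqcup J_m$, where $m\ge1$ and $B$ is independent modulo each $J_a$. For each $\ell\neq p$ let sheaves $\mathcal F_i$ be given that satisfy (A2) and (A3), with the morphisms in (A2) independent of $\ell$. Then, for some $\ell$,*
$$s\Big(\bigotimes_{i\in I}\lambda_i^*\mathcal F_i\Big)\ge2^{-m}|B| .$$

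*Proof.* By the independence hypothesis there are linear maps $\phi_a:\mathbb A^B\to\mathbb A^d$ such that $l_i\circ\phi_a$ is the $i$th coordinate for $i\in B$, and $l_j\circ\phi_a=0$ for $j\in J_a$. Pull back along the surjection
$$\mathbb A^d\times(\mathbb A^B)^m\to\mathbb A^d,\qquad(y,x_1,\dots,x_m)\mapsto y+\sum_a\phi_a(x_a).$$
This preserves $s$. The resulting sheaf is $\mathcal T_0=\mathcal B\otimes\mathcal G_1\otimes\dots\otimes\mathcal G_m$, where
$$\mathcal B=\bigotimes_{i\in B}\mathcal F_i\big(\lambda_i(y)+x_{1,i}+\dots+x_{m,i}\big)$$
and $\mathcal G_a$ is the product of the factors indexed by $J_a$. Here arguments in parentheses denote pullback. The sheaf $\mathcal G_a$ does not depend on $x_a$.

For $1\le a\le m$, double the first $a$ blocks of variables and put
$$\mathcal T_a=\bigotimes_{\omega\in\{0,1\}^a}(\mathcal B\otimes\mathcal G_{a+1}\otimes\dots\otimes\mathcal G_m)^{\tau^{|\omega|}}(y,x_1^{\omega_1},\dots,x_a^{\omega_a},x_{a+1},\dots,x_m).$$
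Let $\mathcal K_a$ be $\mathcal T_{a-1}$ with all copies of $\mathcal G_a$ removed, and let $\pi_a$ be the projection that forgets $x_a$. The removed factors are pulled back along $\pi_a$. Moreover $\mathcal T_a=\mathrm{pr}_0^*\mathcal K_a\otimes\mathrm{pr}_1^*\mathcal K_a^\tau$.

Since $Rf_!\overline{\mathbb Q}_\ell$ is invariant under $\tau$, each $\mathcal F_i^{\tau^j}$ satisfies (A2) with the same morphism as $\mathcal F_i$. By base change and the Künneth formula, a shift of $R\pi_{a!}\mathcal K_a$ is a direct summand of $Rg_{a!}\overline{\mathbb Q}_\ell$. Here $g_a$ is a fibre product of pullbacks of those morphisms, followed by $\pi_a$. In particular, **$g_a$ depends on neither $\ell$ nor $\tau$**.

Choose $\ell$ and $\tau$ by applying Proposition 3 to $g_1,\dots,g_m$. Lemma 4 then gives $s(\mathcal T_{a-1})\ge\frac12s(\mathcal T_a)$ for every $a$.

Finally, translate both $x_{1,i}^0$ and $x_{1,i}^1$ by $\lambda_i(y)$, for each $i\in B$. This identifies $\mathcal T_m$ with the external product of the constant sheaf on $\mathbb A^d$ and the sheaves $\mathcal U_m(\mathcal F_i)$, $i\in B$. Lemma 5 gives $s(\mathcal T_m)\ge|B|$. ∎

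## 6. Linear relations among Frobenius conjugates

Let $\sigma(x)=x^q$. Let $V_0\subset E$ be a $k$-subspace with basis $e_1,\dots,e_d$, and put
$$l_i(y)=\sum_{j=1}^d\sigma^i(e_j)\,y_j\qquad(0\le i<n).$$
These forms are defined over $E$, so independence over $\bar k$ may be tested over $E$. For $\alpha_i\in E$, we have $\sum\alpha_il_i=0$ if and only if $\sum\alpha_i\sigma^i$ vanishes on $V_0$.

**Proposition 7.** *Let $L\ge1$ be an integer with $2L-1\le d$. Suppose that $\dim(V_0\cap cF)\le d-L$ for all proper subfields $F$ and all $c\in E^\times$. Put $M=\lceil n/L\rceil$. Then there is a partition*
$$\{0,\dots,n-1\}=B\sqcup J_1\sqcup\dots\sqcup J_{2M-1},$$
*with empty parts allowed, such that $|B|\ge L/M$ and $B$ is independent modulo each $J_a$.*

*Proof.* We use skew polynomials over $E$ in a variable $T$, with $T\alpha=\alpha^qT$. They embed in the division ring of skew Laurent series. Write $\operatorname{ord}$ for the lowest exponent, which is additive on products, and $\operatorname{supp}$ for the set of exponents that occur.

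Skew Laurent polynomials act on $E$ through $T\mapsto\sigma$. A nonzero polynomial of degree $j$ has kernel of $k$-dimension at most $j$. In particular $l_0,\dots,l_{d-1}$ are independent.

Cut $\{0,\dots,n-1\}$ into consecutive blocks $I_0,\dots,I_{M-1}$ of length $L$, the last possibly shorter. Fix $a\ge1$ and put $b=aL$. Call a pair of skew polynomials $(P,R)$ an *$a$-relation* if
$$P\neq0,\qquad\deg P<L,\qquad\deg R<|I_a|,\qquad P(\sigma)=R(\sigma)\sigma^b\ \text{ on }V_0 .$$
Necessarily $R\ne0$.

*Step 1: the series $\Theta_a=R^{-1}P$ is the same for all $a$-relations.* Let $(P',R')$ be another $a$-relation. The equation $AR=A'R'$, with $\deg A,\deg A'<L$, is a system of $2L-1$ homogeneous $E$-linear equations in $2L$ unknowns. It has a nonzero solution, and then both $A$ and $A'$ are nonzero.

The polynomial $AP-A'P'$ kills $V_0$ and has degree at most $2L-2<d$. It is therefore zero, and
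$$R^{-1}P=(AR)^{-1}AP=(A'R')^{-1}A'P'=R'^{-1}P'.$$

*Step 2: $\Theta_a$ is not a monomial.* Suppose that $P=R\alpha T^\nu$. Then $\nu=\operatorname{ord}P-\operatorname{ord}R$ satisfies $-|I_a|<\nu<L$, so $0<b-\nu<n$.

The operator $\sigma^b-\alpha\sigma^\nu$ maps $V_0$ into $\ker R(\sigma)$, which has dimension less than $L$. So the kernel of $\sigma^b-\alpha\sigma^\nu$ meets $V_0$ in dimension greater than $d-L$.

The ratio of any two nonzero elements of that kernel is fixed by $\sigma^{b-\nu}$. Thus the kernel lies in $cF$ for some $c\in E^\times$ and some proper subfield $F$. This contradicts the hypothesis.

*Step 3: the partition.* If an $a$-relation exists, write
$$\Theta_a=\alpha_aT^{\nu_a}+\alpha_a'T^{\nu_a+u_a}+\text{higher terms},\qquad\alpha_a\alpha_a'\neq0,\quad u_a\ge1 .$$
Otherwise put $\nu_a=0$ and $u_a=1$.

Choose $B\subset I_0$ greedily in increasing order, so that no two of its elements differ by any of $u_1,\dots,u_{M-1}$. Each chosen element excludes at most $M-1$ later ones. Hence $|B|\ge L/M$. As the remaining parts take $I_0\setminus B$ and, for $1\le a<M$, the two sets
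$$I_a'=\{aL+i\in I_a:\ i+\nu_a\in B\},\qquad I_a''=I_a\setminus I_a' .$$

The set $B$ is independent modulo $I_0\setminus B$, since $L\le d$. Suppose that it is not independent modulo some $J\in\{I_a',I_a''\}$. Then there is an $a$-relation with $\operatorname{supp}P\subset B$ and $aL+\operatorname{supp}R\subset J$.

Put $i=\operatorname{ord}R$. From $P=R\Theta_a$ we get $i+\nu_a=\operatorname{ord}P\in B$. Thus $J=I_a'$, and so $\nu_a+\operatorname{supp}R\subset B$. It follows that
$$P-R\alpha_aT^{\nu_a}=R\,(\alpha_a'T^{\nu_a+u_a}+\cdots)$$
is supported in $B$. Its order is $i+\nu_a+u_a$. So $B$ contains two elements that differ by $u_a$, a contradiction. ∎

## 7. Proof of Theorem B

Write $V=v+V_0$, keep the notation of §6, and put $\lambda_i=\sigma^i(v)+l_i$. Then $\lambda_0$ maps $k^d$ bijectively onto $V$.

For any $\ell\ne p$, let $\mathcal F$ be the sheaf attached to $t$. Let $\mathcal F_i$ be the conjugate of $\mathcal F_{\bar k}$ under the automorphism $x\mapsto x^{q^i}$ of the ground field $\bar k$. It is lisse outside $\sigma^i(S)$ and has $c(\mathcal F_i)\le C$. It satisfies (A3), and it satisfies (A2) with the conjugate morphism.

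The open subset of $\mathbb A^d$ on which $\lambda_i\notin\sigma^i(S)$ for all $i$ is Galois stable. It therefore comes from an open subset $\Omega\subset\mathbb A^d_k$. Let $\mathcal G$ be the tensor induction of $\lambda_0^*\mathcal F$ from $\pi_1(\Omega_E)$ to $\pi_1(\Omega)$.

We use the two basic properties of tensor induction, as in [GLT, §3]. First, the restriction of $\mathcal G$ to $\Omega_E$ is the tensor product of the Galois conjugates of $\lambda_0^*\mathcal F$. So $\mathcal G$ is mixed of weights $\le0$, and
$$\mathcal G_{\bar k}\cong\bigotimes_{i=0}^{n-1}\lambda_i^*\mathcal F_i\quad\text{on }\Omega_{\bar k}.$$
Second, a Frobenius element at $y\in\Omega(k)$ permutes the tensor factors cyclically. Its trace is the trace of its $n$th power on $\lambda_0^*\mathcal F$, namely $t(\lambda_0(y))$.

For $y\in k^d\setminus\Omega(k)$ we have $t(\lambda_0(y))=0$. The trace formula now gives
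$$\sum_{x\in V}t(x)=\sum_j(-1)^j\operatorname{tr}\big(\mathrm{Frob}_q\mid H^j_c(\Omega,\mathcal G)\big).\tag{4}$$
The groups in (4) are the cohomology groups of $\bigotimes_i\lambda_i^*\mathcal F_i$ on $\mathbb A^d$, since that sheaf vanishes outside $\Omega$. By Proposition 1 their total dimension is at most $C^n$, for every $\ell$.

Take $L=\lceil\delta n/2\rceil$. Since $V$ is $\delta$-spread, Proposition 7 applies, with $M\le\lceil2/\delta\rceil$ and $|B|\ge L/M\ge n/M^2$. By Proposition 6 there is a prime $\ell$ for which
$$s\Big(\bigotimes_i\lambda_i^*\mathcal F_i\Big)\ge\frac{n}{M^2\,2^{2M-1}}\ge2\eta(\delta)n .$$
For this $\ell$, only degrees $j\le2d-2\eta(\delta)n$ occur in (4). By Deligne [De, 3.3.1], the eigenvalues in degree $j$ have absolute value at most $q^{j/2}$. The sum is therefore at most $C^nq^{d-\eta(\delta)n}$ in absolute value. ∎

## 8. Proof of Theorem A

Every large subspace contains a dilate of a spread subspace of a large subfield.

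**Lemma 8.** *Let $V_0\subset E$ be a subspace of dimension at least $\delta n$. There are a subfield $F$ with $[E:F]\le2/\delta$, an element $c\in E^\times$, and a subspace $W\subset F$ such that $cW\subset V_0$ and $W$ is $(\delta/4)$-spread in $F$.*

*Proof.* Choose $(F,c)$, with $F=E$ allowed, to maximize
$$\dim(V_0\cap cF)-\tfrac\delta2[F:k].$$
Put $W=c^{-1}V_0\cap F$ and $m=[F:k]$. Comparison with $(E,1)$ gives $m\ge\dim W\ge\delta n/2$.

Let $F'\subsetneq F$ be a subfield and let $c'\in F^\times$. Since $[F':k]\le m/2$, comparison with $(F',cc')$ gives $\dim(W\cap c'F')\le\dim W-\delta m/4$. ∎

**Lemma 9.** *Let $F\subset E$ be a subfield and let $a\in E$. Suppose that $\chi$ is nontrivial on $F(a)^\times$.*

*(i) The function $x\mapsto\chi(x+a)$ on $F$ is admissible of complexity at most $3+[E:F]$.*

*(ii) If $a'\in E$ is not conjugate to $a$ over $F$, then $x\mapsto\chi(x+a)\bar\chi(x+a')$ is admissible on $F$, of complexity at most $3+2[E:F]$.*

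*Proof.* Take the tensor induction, from $F(a)$ to $F$, of the Kummer sheaf of $\chi|_{F(a)^\times}$ evaluated at $x+a$. It has rank one, weight zero, and trace function $\chi(x+a)$.

Geometrically it is a product of nontrivial Kummer sheaves, one centred at each conjugate $-a_j$ of $-a$. So it is tame and is ramified at $-a$. Adjoining $(N-1)$th roots of all the $x+a_j$ gives a finite étale cover as required in (A2). This proves (i).

For (ii), tensor with the corresponding sheaf for $\bar\chi$ and $a'$. That sheaf is tame and is lisse at $-a$, so the product is still ramified there. For (A2) use the fibre product of the two covers. ∎

*Proof of Theorem A.* Put $\eta=\eta(\delta/4)$, $q_0=(3+2/\delta)^{2/\eta}$ and $\varepsilon=\delta\eta/4$. Take $F,c,W$ from Lemma 8, and partition $V$ into cosets $c(a+W)$.

If $\chi$ is nontrivial on $F(a)^\times$, apply Theorem B over $F$, using Lemma 9(i). The sum over that coset is at most $|W||F|^{-\eta/2}\le|W|N^{-\varepsilon}$ in absolute value.

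Every other coset lies in $V\cap cF'$, where $F'=F(a)$ is a subfield on which $\chi$ is trivial. There are at most $[E:F]\le2/\delta$ fields between $F$ and $E$. Adding the two contributions proves the theorem. ∎

## 9. Proof of Theorem C

Take $k=\mathbb F_p$, and put
$$\eta=\eta(\delta/8),\qquad p_0=(3+8/\delta)^{2/\eta},\qquad\gamma=\delta\eta/16 .$$
Implied constants may depend on $\delta$ and $p$, so we may assume that $N$ is large. We write $\mathbb E$ for an average. Given $B\subset E$ with $|B|\ge N^\delta$, define
$$\Phi(x)=\big|\mathbb E_{b\in B}\,\chi(x+b)\big|\in[0,1].$$

### 9.1. Averages over subspaces

We claim that
$$\mathbb E_{x\in V}\Phi(x)\ll N^{-\gamma}\quad\text{for every affine subspace }V\text{ with }|V|\ge N^{\delta/2}.\tag{5}$$

Apply Lemma 8 with $\delta/2$ in place of $\delta$. Then $|F|\ge N^{\delta/4}$, so $\chi$ is nontrivial on $F^\times$. The average of $\Phi^2$ over a coset $c(a+W)$ is
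$$\mathbb E_{b,b'\in B}\,\mathbb E_{x\in W}\,\chi(x+a+b/c)\,\bar\chi(x+a+b'/c).$$
For each $b$, at most $4/\delta$ values of $b'$ make the two shifts conjugate over $F$. For all other pairs, Lemma 9(ii) and Theorem B bound the inner average by $|F|^{-\eta/2}\le N^{-2\gamma}$. Thus $\mathbb E_V\Phi^2\ll N^{-2\gamma}$, which gives (5).

### 9.2. Small doubling

We use the following theorem of Gowers, Green, Manners and Tao [GGMT, Theorem 1.1].

*If $A\subset\mathbb F_p^n$ is nonempty and $|A+A|\le K|A|$, then $A$ is covered by at most $(2K)^{D_0}$ cosets of a subspace $H$ with $|H|\le|A|$. Here $D_0$ depends only on $p$.*

Take $K=N^\varepsilon$ with $\varepsilon\le\gamma/(D_0+1)$. Then $|H|\ge(2K)^{-D_0}|A|\ge N^{\delta/2}$. Applying (5) to each coset gives
$$\mathbb E_{a\in A}\Phi(a)\ll K^{D_0}N^{-\gamma}\le N^{-\varepsilon}.$$
This proves (b).

### 9.3. Arbitrary sets

We use a flattening argument in the style of Bourgain and Gamburd [BG]. Lewko [Le] combines flattening with [GGMT] in a similar way for polynomial phases.

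Let $\mathsf E(A)=\|1_A*1_A\|_2^2$ be the additive energy, with counting measure. The Balog–Szemerédi–Gowers theorem [TV, §2.5] says that if $K\ge2$ and $\mathsf E(A)\ge|A|^3/K$, then some $A'\subset A$ has $|A'|\ge K^{-O(1)}|A|$ and $|A'+A'|\le K^{O(1)}|A'|$. Together with [GGMT] and the bound $\mathsf E(A)\le|A|^3$, it gives a constant $D_1=D_1(p)$ with the following property.

$(\ast\ast)$ *If $K\ge2$, $|A|\le M$ and $\mathsf E(A)\ge K^{-4}M^3$, then some affine subspace $V$ has $|V|\le M$ and $|A\cap V|\ge K^{-D_1}M$.*

Put $\kappa=\gamma/(D_1+1)$ and $K=\lceil N^\kappa\rceil$. Call $\mu:E\to[0,1/M]$ an *$M$-source* if its total mass is at most $1$. Call $\rho:E\to[0,\infty)$ *negligible* if
$$\max_z\sum_x\rho(x)\Phi(x+z)\ll1/K .$$
Convolution with a nonnegative function of mass at most $1$ preserves negligibility.

**Claim.** *For an integer $M\ge N^\delta$, the convolution of two $M$-sources is the sum of a $KM$-source and a negligible function.*

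Every $M$-source is a convex combination of functions $M^{-1}1_A$ with $|A|\le M$. So it suffices to treat $M^{-1}1_A$ and $M^{-1}1_{A'}$.

As long as the remaining part of $A$ has energy at least $K^{-4}M^3$, remove its intersection with an affine subspace given by $(\ast\ast)$. This stops after at most $K^{D_1}$ steps. It leaves a set $A_0$ with $\mathsf E(A_0)<K^{-4}M^3$.

Each subspace used has size between $K^{-D_1}M\ge N^{\delta/2}$ and $M$. Since $K^{D_1}N^{-\gamma}\ll1/K$, (5) shows that $M^{-1}1_{A\setminus A_0}$ is negligible.

It remains to treat $\mu=M^{-2}1_{A_0}*1_{A'}$. By Plancherel and Cauchy–Schwarz,
$$\|\mu\|_2^2\le M^{-4}\,\mathsf E(A_0)^{1/2}\,\mathsf E(A')^{1/2}\le K^{-2}M^{-1}.$$
So the restriction of $\mu$ to the set where $\mu>1/(KM)$ has mass at most $1/K$, and is negligible. The rest of $\mu$ is a $KM$-source. This proves the claim.

Now put $M_0=\lceil N^\delta\rceil$ and $j=\lceil1/\kappa\rceil$. Iterating the claim $j$ times shows that a convolution of $2^j$ $M_0$-sources is the sum of a $K^jM_0$-source and a negligible function. Since $K^j\ge N$, that source has total mass at most $N^{-\delta}$.

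Take $r=2^j+1$ and $B=A_r$. The uniform measures on $A_1,\dots,A_{r-1}$ are $M_0$-sources, so
$$\mathbb E_{a_1\in A_1,\dots,a_{r-1}\in A_{r-1}}\Phi(a_1+\dots+a_{r-1})\ll N^{-\kappa}.$$
This proves (a). Both parts hold with $\varepsilon=\min\{\kappa,\gamma/(D_0+1)\}$. ∎
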